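\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Critical well-posedness and self-similar dynamics]{Critical Well-Posedness and Self-Similar Dynamics for one-dimensional KdV-type Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove small-data global well-posedness for a family of KdV-type equations in a scale-invariant space which contains the singular initial values of self-similar solutions. The family includes the modified Benjamin--Ono, modified Korteweg--de Vries and quartic Korteweg--de Vries equations. We describe the solutions at all frequency scales, and show that small self-similar solutions are unique and stable under critical perturbations, both at the singular time and at infinity. In the mass-critical case, we also prove that the high-frequency amplitude of a self-similar solution of any size has the same modulus as its low-frequency amplitude.
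\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Consider real-valued solutions of
\begin{equation}\label{eq}
u_t+\partial_x\big(|D|^\alpha u+\mu u^p\big)=0,\qquad t>0,\quad x\in\R,\quad \mu=\pm1,
\end{equation}
where, throughout the paper,
\begin{equation}\label{range}
\alpha\ge1,\qquad p\ge3\ \text{is an integer},\qquad \beta:=\frac{\alpha}{p-1}<\frac32,\qquad n:=\alpha+1.
\end{equation}
Up to a reflection in $x$, this family contains
\begin{itemize}
\item the modified Benjamin--Ono equation (mBO), for which $(\alpha,p,\beta)=(1,3,\frac12)$;
\item the modified Korteweg--de Vries equation (mKdV), for which $(\alpha,p,\beta)=(2,3,1)$;
\item the quartic Korteweg--de Vries equation (4KdV), for which $(\alpha,p,\beta)=(2,4,\frac23)$.
\end{itemize}
Equation \eqref{eq} is invariant under $u_\lambda(t,x)=\lambda^\beta u(\lambda^nt,\lambda x)$. A solution fixed by all these dilations is called self-similar. Its initial value is a homogeneous distribution $h_c$, with
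\[
\widehat{h_c}(\xi)=c\,\xi^{\beta-1}\quad\text{for }\xi>0,\qquad c\in\C .
\]
For mKdV, $h_c$ is a combination of the Dirac mass and $\mathrm{p.v.}\frac1x$. For mBO, it is a combination of $x_+^{-1/2}$ and $x_-^{-1/2}$.

Solving the equation for the self-similar profile produces one solution with datum $h_c$. This leaves open whether there are other solutions, whether this one is the limit of smooth solutions, and whether it persists when $h_c$ is perturbed. These questions call for a Cauchy theory that starts at $t=0$ in a scale-invariant space containing $h_c$. We give such a theory in the whole range \eqref{range}.

\subsection{Previous works}

\begin{itemize}
\item For mBO, Kenig and Takaoka \cite{KT} proved well-posedness in $H^{1/2}$, half a derivative above scaling. Small, regular and localized solutions were studied by Hayashi and Naumkin \cite{HNbo}; see also Byars \cite{By}. Small self-similar solutions with real $c$ were constructed by Correia, Pereira and Santos \cite{CPS}, whose article is our starting point. They also propose to continue the self-similar curve to large amplitudes, and to look for finite-energy profiles at points where the high-frequency amplitude $A$ vanishes.

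\item For mKdV, self-similar solutions govern the long-time behavior of small solutions \cite{HN,GPR,HG}, but they lie just outside the theories of \cite{GV,HKV}. Correia, C\^ote and Vega described them in Fourier space \cite{CCV1} and solved the equation in a critical space with data at a \emph{positive} time \cite{CCV2}. They left open the behavior near $t=0$, as well as backward uniqueness. Correia and C\^ote \cite{CC1,CC2} then proved stability at $t=0$ under \emph{subcritical} perturbations.

\item For higher powers, there are critical theories in unweighted spaces: see \cite{Tao,KM} for 4KdV, \cite{MR} for $\alpha=2$, $p\ge5$, and \cite{Ve} for $\alpha=1$, $p\ge5$. The Besov spaces of \cite{KM,MR} contain $h_c$. Molinet, Vento and Weissler \cite{MVW} constructed small self-similar solutions for $1<\alpha\le2$, $p\ge4$ and $p-1>\alpha/(\alpha-1)$. The Fourier asymptotics for 4KdV were obtained in \cite{CPS}.
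\end{itemize}

\subsection{Main results}

Write $\jap{s}=\max\{1,|s|\}$ and $\Lambda=\xi\partial_\xi$. Set
\[
\theta=\frac{3/2-\beta}{n},\qquad \sigma=\max\{0,\tfrac12-\beta\},\qquad\text{and fix}\quad \sigma<\eta<\min\{\tfrac12,\tfrac32-\beta\}.
\]
Let $u$ be a real distribution with locally integrable Fourier transform. Its \emph{profile} at time $t\ge0$ is the function $g$ on $(0,\infty)$ given by
\[
\widehat u(\xi)=\xi^{\beta-1}e^{-it\xi^n}g(\xi).
\]
We define
\begin{equation}\label{norm}
\|u\|_{X_t}=\sup_{K>0}|g(K)|+\sup_{K>0}\jap{t^{1/n}K}^{-\eta}|\Lambda g|_K,\qquad
|f|_K^2:=\int_{K/2}^{2K}|f(\xi)|^2\,\frac{d\xi}{\xi}.
\end{equation}
We denote the profile of $u(t)$ by $g(t,\xi)$ and that of $u_0$ by $g_0$. The profile of $u_\lambda$ is $g(\lambda^nt,\xi/\lambda)$, so that $\|u_\lambda(t)\|_{X_t}=\|u(\lambda^nt)\|_{X_{\lambda^nt}}$.

The space of data is $X:=X_0$. It is scale-invariant, and $\|h_c\|_X=|c|$. The profile of an element of $X$ need not have a limit at $0$ or at $\infty$. For mBO, $X$ also contains every $u_0\in L^2$ with $x\partial_xu_0\in L^2$.

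Let $E(t)=e^{-t\partial_x|D|^\alpha}$. A \emph{solution} on $[0,T]$ with datum $u_0\in X$ is a continuous function on $(0,T]\times\R$, bounded for each $t$, such that $u^p\in L^1((0,T);L^2)$ and
\begin{equation}\label{duhamel}
u(t)=E(t)u_0-\mu\int_0^tE(t-s)\partial_x(u^p)(s)\,ds,\qquad 0<t\le T.
\end{equation}
We set $u(0)=u_0$. In physical space we use the weights
\[
N(x)=\jap{x}^{1/\alpha},\qquad R=N^{\beta-n/2}=N^{\beta-1/2}\jap{x}^{-1/2},\qquad U=R+\jap{x}^{-\beta}.
\]
We say that $u$ is \emph{$M$-dispersive} if it is $C^1$ in $x$ for $t>0$ and
\begin{equation}\label{disp}
|u(t,x)|\le Mt^{-\beta/n}\,U(t^{-1/n}x),\qquad |u_x(t,x)|\le Mt^{-(\beta+1)/n}\,(NR)(t^{-1/n}x).
\end{equation}
For mBO, these bounds read $|u|\lesssim M(|x|+\sqrt t)^{-1/2}$ and $|u_x|\lesssim Mt^{-1}(|x|+\sqrt t)^{1/2}$.

\begin{theorem}[Critical global well-posedness]\label{thm:gwp}
There exist $\eps_0,\eps_1,\nu_0>0$ with the following properties.
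\begin{enumerate}
\item[(i)] If $\|u_0\|_X\le\eps_0$, there is a global $\eps_1$-dispersive solution with datum $u_0$. It satisfies $\sup_{t\ge0}\|u(t)\|_{X_t}\lesssim\|u_0\|_X$, and \eqref{disp} holds with $M\lesssim\|u_0\|_X$. For $t>0$, it is a locally uniform limit of smooth solutions.
\item[(ii)] On any interval $[0,T]$, each datum has at most one $\eps_1$-dispersive solution. For arbitrary $M$, two $M$-dispersive solutions which agree at one positive time agree at all times.
\item[(iii)] Let $g_1,g_2$ be the profiles of two solutions given by (i), and let $|\nu|\le\nu_0$. If $|g_1(0)-g_2(0)|_K\le dK^\nu$ for all $K>0$, then
\[
|g_1(t)-g_2(t)|_K\lesssim dK^\nu\jap{t^{1/n}K}^\eta\qquad\text{for all }t,K>0.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Asymptotics at all scales]\label{thm:asym}
There exists $\delta>0$ such that the following holds. Let $u$ be a global solution with $M=\sup_{t\ge0}\|u(t)\|_{X_t}<\infty$, not necessarily small. Then there is a bounded function $G$ such that
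\begin{align}
|g(t,\xi)-g_0(\xi)|&\le C_M(t\xi^n)^{\delta},&& t\xi^n\le1,\label{aslow}\\
|g(t,\xi)-G(\xi)e^{-i\mu\Theta(t,\xi)}|&\le C_M(t\xi^n)^{-\delta},&& t\xi^n\ge1.\label{ashigh}
\end{align}
Here $C_M\lesssim M$ if $M\le1$, and
\[
\Theta(t,\xi)=\gamma_1|G(\xi)|^2\log(t\xi^n)+\gamma_2\int_{2/\xi}^{2t\xi}u_0(x)^{p-1}dx,\qquad
\gamma_1=\frac{3}{2\pi n\alpha}\one_{p=3},\quad \gamma_2=\frac p2\one_{\alpha=1}.
\]
\end{theorem}

The integral is present only when $\alpha=1$. In that case, $u_0$ is a function bounded by $CM|x|^{-\beta}$.

\begin{theorem}[Self-similar solutions and their stability]\label{thm:ss}
Let $c\in\C$ with $|c|\le\eps_0$. The solution $S_c$ with datum $h_c$ is self-similar. Its profile is $W(t^{1/n}\xi)$, where $W(0^+)=c$ and, for some $A\in\C$,
\begin{equation}\label{W}
W(\xi)=Ae^{-i\mu\gamma\log\xi}+O(\xi^{-\delta})\quad\text{as }\xi\to\infty,\qquad \gamma=n\gamma_1|A|^2+2\gamma_2h_c(1)^{p-1}.
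\end{equation}
Let $u$ be any solution given by Theorem \ref{thm:gwp}(i), and set $e(t)=t^{\beta/n}\|u(t)-S_c(t)\|_{L^\infty}$. Then
\begin{enumerate}
\item[(i)] $e(t)\to0$ as $t\to0$ if and only if $g_0(\xi)\to c$ as $\xi\to\infty$;
\item[(ii)] $e(t)\to0$ as $t\to\infty$ if and only if $g_0(\xi)\to c$ as $\xi\to0$;
\item[(iii)] if $|\nu|\le\nu_0$ and $|g_0(\xi)-c|\le d\xi^\nu$ for all $\xi>0$, then $e(t)\lesssim(dt^{-\nu/n})^\delta$.
\end{enumerate}
\end{theorem}

In the mass-subcritical case, which includes mKdV and 4KdV, a local solution requires smallness only at infinite frequency.

\begin{theorem}[Large data]\label{thm:large}
Suppose that $\beta>\frac12$, $u_0\in X$ and $\limsup_{K\to\infty}(|g_0(K)|+|\Lambda g_0|_K)<\eps_0$. Then, for some $T>0$, there is a unique $\eps_1$-dispersive solution on $[0,T]$ with datum $u_0$. It satisfies Theorem \ref{thm:ss}(i).
\end{theorem}

Our last result concerns the continuation of the self-similar curve in the mass-critical case, which includes mBO.

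\begin{theorem}[Connection formula at any amplitude]\label{thm:conn}
Suppose that $\beta=\frac12$. Let $u$ be a self-similar solution with datum $h_c$ and $\|u(1)\|_{X_1}<\infty$. Then \eqref{W} holds, and $|A|=|c|$.
\end{theorem}

Thus, within this class, $A$ never vanishes for $c\ne0$, and the route to finite-energy profiles proposed in \cite{CPS} cannot succeed for mBO at a nonzero value of $c$.

\begin{remark}
As far as we know, Theorem \ref{thm:gwp} is the first well-posedness result for mBO in a scale-invariant space. For mKdV, it gives stability at the singular time under perturbations which are as singular as $S_c$ itself. The subcritical perturbations of \cite{CC2} are allowed to have larger derivatives in $\xi$, so neither result contains the other. When $\alpha=2$ and $p\ge4$, small-data existence follows from \cite{KM,MR}, and our contribution is the description of the solutions.
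\end{remark}

\begin{remark}
For mBO, $h_c(1)=\pi^{-1/2}\re(ce^{i\pi/4})$. For real $c$, this gives $\gamma=\frac3{2\pi}(|A|^2+c^2)=\frac3\pi c^2$. The coefficient of $|A|^2$ agrees with \cite{CPS}, while that of $c^2$ is four times larger. The difference appears to come from the Jacobian of the substitution $\eta_j=y_j^2$ in their treatment of the high$\times$low$\times$low interaction. On the other hand, \cite{CPS} gives pointwise asymptotics for $W'$, which we do not.
\end{remark}

\subsection{Overview of the method}

Following Hayashi and Naumkin \cite{HN}, we control $\Lambda g$ through the scaling field $v=\beta u+xu_x+ntu_t$. Both $v$ and the difference of two solutions satisfy an equation of the form
\begin{equation}\label{lin}
h_t+\partial_x\big(|D|^\alpha h+qh\big)=0,
\end{equation}
with $\|q_x\|_{L^\infty}\le\kappa/t$ and $\kappa$ small. The usual energy estimate loses a factor $(t/s)^{C\kappa}$ between times $s$ and $t$, so it gives nothing when $s=0$. Moreover, for critical data, $v$ need not belong to any homogeneous Sobolev space.
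\begin{itemize}
\item The main point is that the frequency $K$ is affected by this loss only after the time $K^{-n}$. We prove a frequency-by-frequency estimate for \eqref{lin} whose loss is $\jap{t^{1/n}K}^\eta$. It is scale-invariant and holds from $t=0$.
\item The weight $\jap{t^{1/n}K}^{-\eta}$ places the high frequencies at a Sobolev index in $(-1,0)$. There, a Lipschitz bound on $q$ is enough to handle the derivative in the nonlinearity, and no gauge transform is needed, even for mBO.
\item The bound on $g$ itself must have no loss. We obtain it by testing with wave packets, a method due to Ifrim and Tataru \cite{IT} and applied to mKdV in \cite{HG}. The resonant interactions only rotate the phase of $g$.
\item For uniqueness, the antiderivative of the difference of two solutions is $O(t^\theta)$ in $L^2$, which outweighs the loss $t^{-C\kappa}$. Positive powers of $t$ play a similar role in \cite{CC1,CC2}.
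\end{itemize}

\subsection{Future perspectives}

The space $X$ is not translation-invariant, and we do not prove well-posedness of mBO in $L^2$. We do not treat the stability of large self-similar solutions, nor the cubic Schr\"odinger equation, since the derivative in the nonlinearity is essential to our low-frequency estimates. Finally, we construct no finite-energy profiles. Theorem \ref{thm:conn} suggests looking for them in the range $\beta<\frac12$, as Koch \cite{Ko} did for the slightly supercritical generalized KdV equation.

\bigskip\noindent\textbf{Organization of the paper.}
Section \ref{sec:gwp} states three estimates and deduces Theorem \ref{thm:gwp} from them. Theorem \ref{thm:asym} is proved in Section \ref{sec:asym}, and Theorems \ref{thm:ss}--\ref{thm:conn} in Section \ref{sec:ss}. The three estimates are proved in Sections \ref{sec:point}--\ref{sec:prof}.

\bigskip\noindent\textbf{Notation.}
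We use $\widehat u(\xi)=\int e^{-ix\xi}u\,dx$. Implicit constants depend only on $\alpha,p,\eta$, as does the exponent $\delta>0$, which may decrease from line to line. Fix a smooth nonincreasing function $m$ with $m=1$ on $[0,1]$ and $m=0$ on $[2,\infty)$. For $K>0$, set
\[
P_{\le K}=m(|D|/K),\qquad P_K=P_{\le K}-P_{\le K/2},\qquad [h]_K=K^{1/2-\beta}\|P_Kh\|_{L^2}.
\]
Sums over frequencies run over $2^{\mathbb Z}$. If $h$ has profile $f$, then $[h]_K\lesssim|f|_K\lesssim\sup_{K/2\le J\le2K}[h]_J$. We will also use the Sobolev inequality
\begin{equation}\label{sob}
|f(K)|^2\lesssim|f|_K\big(|f|_K+|\Lambda f|_K\big).
\end{equation}

\section{Global solutions from critical data}\label{sec:gwp}

We have $R^{p-1}=N^{\alpha-(p-1)n/2}\le N^{-1}$ and $\jap{x}^{-\beta(p-1)}=\jap{x}^{-\alpha}$. Moreover, $U\sim R\ge\jap{x}^{-1/2}$ if $\beta\ge\frac12$, while $U\sim\jap{x}^{-\beta}$ and $R\le\jap{x}^{-1/2}$ if $\beta\le\frac12$. Consequently,
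\begin{equation}\label{weights}
U^{p-1}\lesssim N^{-1},\qquad U^{p-2}NR\lesssim \frac RU\lesssim\jap{x}^{-\sigma},\qquad U^p\in L^2,\qquad U^{p-1}\in L^2\ \text{ if }\beta\le\tfrac12 .
\end{equation}
The third property uses $\beta<\frac32$. We call a real function $q$ \emph{$\kappa$-admissible} if
\[
|q(t,x)|\le\kappa\,t^{-\alpha/n}U(t^{-1/n}x)^{p-1},\qquad |q_x(t,x)|\le\kappa\,t^{-1}\jap{t^{-1/n}x}^{-\sigma}.
\]
By \eqref{weights}, if $u_1$ and $u_2$ are $M$-dispersive, then
\begin{equation}\label{q}
q[u_1,u_2]:=\mu\sum_{j=0}^{p-1}u_1^ju_2^{p-1-j}\ \text{ is $CM^{p-1}$-admissible},\qquad \|u_1^p(t)\|_{L^2}\lesssim M^pt^{\theta-1}.
\end{equation}
In terms of the profile, \eqref{duhamel} becomes
\begin{equation}\label{gt}
\partial_tg=-i\mu\,\xi^{2-\beta}e^{it\xi^n}\widehat{u^p}.
\end{equation}
Hence an $M$-dispersive solution satisfies
\begin{equation}\label{time}
|g(t)-g(s)|_K\lesssim M^pK^{n\theta}(t^\theta-s^\theta),\qquad 0\le s\le t.
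\end{equation}

We now state the three estimates on which the paper rests.

\begin{prop}[Pointwise and multilinear estimates]\label{prop:point}
If $t>0$ and $\|u\|_{X_t}\le M$, then $u\in C^1$ and \eqref{disp} holds at time $t$ with $CM$ in place of $M$. Moreover, for all $K>0$,
\begin{equation}\label{multi}
\|P_Ku\|_{L^\infty}\lesssim MK^\beta\jap{t^{1/n}K}^{-n/2},\qquad t\,[\partial_x(u^p)]_K\lesssim M^p.
\end{equation}
\end{prop}

\begin{prop}[Linearized estimate]\label{prop:lin}
There exist $\kappa_0,\nu_0>0$, with $\nu_0<\beta-\frac12$ if $\beta>\frac12$, such that the following holds. Let $q,h\in C([0,T];H^\infty)$ be real and satisfy \eqref{lin}, with $q$ being $\kappa_0$-admissible. If $|\nu|\le\nu_0$ and $[h(0)]_K\le K^\nu$ for all $K>0$, then
\[
[h(t)]_K\le2K^\nu\jap{t^{1/n}K}^\eta,\qquad 0\le t\le T,\quad K>0.
\]
\end{prop}

\begin{prop}[Evolution of the profile]\label{prop:prof}
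There exists $\xi_0>1$ such that the following holds. Let $u$ be a solution on $[0,T]$, $1\le T\le2$, with $\|u(t)\|_{X_t}\le M$. Suppose that the second term in \eqref{norm} is at most $M'$ on this interval. Then, for $\xi\ge\xi_0$,
\begin{align}
|g(T,\xi)|&\le|g(1,\xi)|+C(M'+M^p)\xi^{-\delta},\label{step1}\\
g(T,\xi)&=e^{-i\mu\int_1^T\Omega(t,\xi)dt}g(1,\xi)+O(C_M\xi^{-\delta}),\label{step2}
\end{align}
where $\Omega(t,\xi)=\gamma_1t^{-1}|g(t,\xi)|^2+2\gamma_2\,\xi\,u_0(2t\xi)^{p-1}$, and $C_M\lesssim M$ if $M\le1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:gwp}(ii)]
Let $u_1,u_2$ be $M$-dispersive solutions with $u_1(t_0)=u_2(t_0)$, where $t_0\ge0$. Set $q=q[u_1,u_2]$ and
\[
z(t)=-\mu\int_{t_0}^tE(t-s)(u_1^p-u_2^p)(s)\,ds\in C([0,T];L^2).
\]
Then $z_x=u_1-u_2$, and so $\mu(u_1^p-u_2^p)=qz_x\in L^1_tL^2_x$. Since $E(t)$ is unitary, for $s,t>0$ we have
\[
\|z(t)\|_{L^2}^2-\|z(s)\|_{L^2}^2=-2\int_s^t\!\!\int qzz_x=\int_s^t\!\!\int q_xz^2.
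\]
The integration by parts is valid because $qz^2\in W^{1,1}(\R)$ at each positive time. If $t_0>0$, Gronwall's lemma in both time directions gives $z=0$, and the data agree by \eqref{duhamel}.

For the case $t_0=0$, use \eqref{q} to fix $\eps_1$ such that $t\|q_x\|_{L^\infty}\le\theta$ whenever $M\le\eps_1$. As $\|z(s)\|_{L^2}\lesssim s^\theta$,
\[
\|z(t)\|_{L^2}^2\le(t/s)^\theta\|z(s)\|_{L^2}^2\lesssim t^\theta s^\theta .
\]
Letting $s\to0$ gives $z=0$.
\end{proof}

\begin{lemma}[A priori bound]\label{lem:apriori}
Suppose that $g_0\in C_c^\infty(0,\infty)$ and that $\eps=\|u_0\|_X$ is small. Then there is a global solution $u\in C([0,\infty);H^\infty)$, and $\|u(t)\|_{X_t}\lesssim\eps$ for all $t\ge 0$.
\end{lemma}

\begin{proof}
The dispersive term drops out of all $H^k$ energy estimates. The classical energy method \cite{Sa,ABFS} therefore gives a maximal solution $u\in C([0,T^*);H^\infty)$, and $T^*<\infty$ only if $\|u(t)\|_{H^2}$ is unbounded. Let $T<T^*$.

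\textit{Step 1. The scaling field.} For $\lambda$ near $1$, the function $(u_\lambda-u)/(\lambda-1)$ solves \eqref{lin} with $q=q[u_\lambda,u]$. Its datum is bounded in every $H^k$, because $u_0$ is a Schwartz function. By the energy method, it is bounded in $L^\infty([0,T];H^k)$, and so is its time derivative. Letting $\lambda\to1$, we find that
\[
v=\beta u+xu_x+ntu_t\in C([0,T];H^\infty)
\]
solves \eqref{lin} with $q=q[u,u]$. A direct computation shows that the profile of $v$ is $nt\partial_tg-\Lambda g$. Thus, by \eqref{gt},
\begin{equation}\label{Lambda}
-\Lambda g\quad\text{is the profile of}\quad v+\mu nt\,\partial_x(u^p).
\end{equation}
By Duhamel's formula, $u$ and $v$ are $x$-derivatives of functions in $C([0,T];H^\infty)$. Since $\beta<\frac32$, both $g$ and $\Lambda g$ are continuous in $t$ with values in $L^2(d\xi/\xi)$. In particular, $\|u(t)\|_{X_t}$ is finite and continuous.

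\textit{Step 2. Bootstrap.} Suppose that $M=\sup_{t\le T}\|u(t)\|_{X_t}$ is small. By Proposition \ref{prop:point} and \eqref{q}, $q[u,u]$ is $\kappa_0$-admissible. Since $[v(0)]_K\lesssim\eps$, Proposition \ref{prop:lin}, \eqref{multi} and \eqref{Lambda} give
\[
|\Lambda g(t)|_K\lesssim(\eps+M^p)\jap{t^{1/n}K}^\eta .
\]
If $t\xi^n\le\xi_0^n$, then \eqref{time} and \eqref{sob} imply $|g(t,\xi)|\lesssim\eps+M^p$. For later times, apply \eqref{step1} to $u_\lambda$ with $\lambda^n=2^j(\xi_0/\xi)^n$, $j=0,1,\dots$, at the frequency $\lambda\xi=2^{j/n}\xi_0$. The errors form a geometric series, so the same bound holds for all $t\le T$. Thus $M\lesssim\eps+M^p$, and by continuity $\|u(t)\|_{X_t}\lesssim\eps$ on $[0,T^*)$.

\textit{Step 3. Global existence.} The $L^2$ norm is conserved. With $F(u)=\mu u^p$,
\[
\frac d{dt}\int u_{xx}^2=-5\int F''(u)u_xu_{xx}^2-2\int F'''(u)u_x^3u_{xx}.
\]
The first integral is $O(Q)$, where $Q=\int|u|^{p-2}|u_x|u_{xx}^2$. The second vanishes if $p=3$. If $p\ge4$, it is $O(J)$, where $J=\int|u|^{p-3}|u_x|^3|u_{xx}|$. Integrating by parts and using Cauchy--Schwarz,
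\[
I:=\int|u|^{p-4}|u_x|^5=-\frac4{p-3}\int|u|^{p-4}u\,|u_x|^3u_{xx}\lesssim J\le\sqrt{IQ},
\]
so that $J\lesssim Q$. By \eqref{disp} and \eqref{weights}, $Q\lesssim t^{-1}\|u_{xx}\|_{L^2}^2$. Gronwall's lemma, starting at a positive time, shows that $T^*=\infty$.
\end{proof}

\begin{lemma}[Compactness]\label{lem:compact}
Let $u^k$ be solutions on $[0,T]$, with data bounded in $X$ and $\|u^k(t)\|_{X_t}\le M$ for $0<t\le T$. Along a subsequence, $g_0^k\to g_0$ and $g^k\to g$ locally uniformly for $\xi>0$ and $t>0$, and $u^k\to u$ uniformly on $[s,T]\times\R$ for every $s>0$. The limit $u$ is a solution with initial profile $g_0$, and $\|u(t)\|_{X_t}\le M$.
\end{lemma}

\begin{proof}
By \eqref{norm}, \eqref{time} and \eqref{sob}, the profiles are locally bounded and equicontinuous. We apply the Arzel\`a--Ascoli theorem, and the bounds pass to the limit by weak lower semicontinuity. Each $P_Ku^k$ then converges uniformly on $[s,T]\times\R$. Since $0<\beta<n/2$, the first bound in \eqref{multi} is summable in $K$, so $u^k$ converges uniformly as well. By \eqref{disp} and dominated convergence, $(u^k)^p\to u^p$ in $L^1((0,T);L^2)$. We may therefore pass to the limit in \eqref{duhamel}.
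\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gwp}(i) and (iii)]
Mollify $g_0$ at scale $1/k$ in the variable $\log\xi$, and multiply the result by $m(|\log\xi|/k)$. This gives $g_0^k\in C_c^\infty(0,\infty)$, converging locally uniformly to $g_0$. The operation is linear. It is uniformly bounded on $X$, and also for the norm $\sup_KK^{-\nu}|\cdot|_K$.

Lemmas \ref{lem:apriori} and \ref{lem:compact}, with a diagonal argument in $T$, give a global solution with $\|u(t)\|_{X_t}\lesssim\|u_0\|_X$. By Proposition \ref{prop:point}, it is $\eps_1$-dispersive if $\eps_0$ is small. For (iii), the difference of two approximating solutions satisfies \eqref{lin} with $q=q[u_1^k,u_2^k]$. We apply Proposition \ref{prop:lin} and let $k\to\infty$.
\end{proof}

\section{Asymptotics at small and large frequencies}\label{sec:asym}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Estimate \eqref{aslow} follows from \eqref{time} with $s=0$ and \eqref{sob}.

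For \eqref{ashigh}, fix $\xi$ and set
\[
G_1(t)=g(t,\xi)\exp\Big(i\mu\int_{\xi^{-n}}^t\Omega(s,\xi)\,ds\Big).
\]
The expression $\Omega\,dt$ is invariant under scaling. Hence \eqref{step2}, applied to $u_\lambda$ with $\lambda^n=s$, gives
\[
|G_1(t)-G_1(s)|\le C_M(s\xi^n)^{-\delta}\qquad\text{if }s\le t\le2s\text{ and }s\xi^n\ge\xi_0^n.
\]
This bound is trivial when $1\le s\xi^n\le\xi_0^n$. Summing over dyadic intervals, we see that $G_1(t)$ converges to a limit $G_1(\infty)$ with error at most $C_M(t\xi^n)^{-\delta}$. Since $|g|=|G_1|$, the integral
\[
\int_{\xi^{-n}}^t\big(|g(s,\xi)|^2-|G_1(\infty)|^2\big)\frac{ds}s
\]
converges at the same rate to a real number $\varphi$. We conclude by setting $G(\xi)=G_1(\infty)e^{-i\mu\gamma_1\varphi}$.
\end{proof}

\section{Self-similar solutions}\label{sec:ss}

\begin{proof}[Proof of Theorem \ref{thm:ss}]
Every $(S_c)_\lambda$ is an $\eps_1$-dispersive solution with datum $h_c$. By uniqueness, $S_c$ is self-similar, so $g(t,\xi)=W(t^{1/n}\xi)$. Theorem \ref{thm:asym} at $\xi=1$ gives $W(0^+)=c$, and \eqref{W} with $A=G(1)$. Here we used that $h_c(x)^{p-1}=h_c(1)^{p-1}/x$ for $x>0$ when $\alpha=1$.

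For (i) and (ii), observe that $e(\lambda^n)=\|u_\lambda(1)-S_c(1)\|_{L^\infty}$, and that the initial profile of $u_\lambda$ is $g_0(\cdot/\lambda)$. Let $\lambda_k\to0$ in case (i), and $\lambda_k\to\infty$ in case (ii). By Lemma \ref{lem:compact}, a subsequence of $u_{\lambda_k}$ converges to an $\eps_1$-dispersive solution $u^*$ on $[0,1]$.

If $g_0$ has the stated limit, then $u^*$ has datum $h_c$. Hence $u^*=S_c$ and $e(\lambda_k^n)\to0$. Conversely, if $e(\lambda_k^n)\to0$, then $u^*(1)=S_c(1)$. By Theorem \ref{thm:gwp}(ii), $u^*$ has datum $h_c$, and so $g_0(1/\lambda_k)\to c$. Since the original sequence was arbitrary, both equivalences follow.

In (iii), scaling reduces the claim to $t=1$. Theorem \ref{thm:gwp}(iii), Bernstein's inequality and \eqref{multi} give
\[
\|P_K(u-S_c)(1)\|_{L^\infty}\lesssim K^\beta\min\big\{dK^\nu\jap{K}^\eta,\jap{K}^{-n/2}\big\}
\le d^\delta K^{\beta+\delta\nu}\jap{K}^{\delta\eta-(1-\delta)n/2}.
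\]
For small $\delta$, the right-hand side is summable in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $Y_t$ be the norm obtained by inserting the factor $\min\{1,t^{1/n}K\}^{\nu_0}$ into both suprema in \eqref{norm}. If $X_t$ is replaced by $Y_t$, the only change in Lemma \ref{lem:osc} below is that $K^\beta$ becomes $K^{\beta-\nu_0}$ in \eqref{low}. Since $\beta-\nu_0>\frac12$, the low-frequency sums \eqref{b} are unchanged. Therefore \eqref{disp}, the second bound in \eqref{multi}, and \eqref{step1} remain valid. The first bound in \eqref{multi} remains summable, so Lemma \ref{lem:compact} also holds for $Y_t$.

If $T$ is small, the hypothesis gives
\[
|g_0(K)|+|\Lambda g_0|_K\le\eps_0\big(1+(T^{1/n}K)^{-\nu_0}\big)\qquad\text{for all }K>0.
\]
The approximations $g_0^k$ obey the same bound up to a constant. We repeat the proof of Lemma \ref{lem:apriori} on $[0,T]$ for these data, using the norm $Y_t$, which tends to $0$ as $t\to0$. In Step 2, we split $v(0)$ at the frequency $T^{-1/n}$. We apply Proposition \ref{prop:lin} with $\nu=-\nu_0$ to the evolution of the low part under \eqref{lin}, and with $\nu=0$ to that of the high part. As $t\le T$, the bootstrap gives $\|u^k(t)\|_{Y_t}\lesssim\eps_0$.

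After decreasing $\eps_0$ if necessary, Lemma \ref{lem:compact} produces an $\eps_1$-dispersive solution, which is unique by Theorem \ref{thm:gwp}(ii). The proof of Theorem \ref{thm:ss}(i) applies without change, since $u_\lambda$ is defined on $[0,1]$ for small $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
By self-similarity, $\|u(t)\|_{X_t}$ is constant for $t>0$. Theorem \ref{thm:asym} gives $W(0^+)=c$ and \eqref{W}, as before. Let $V=u(1)$. By \eqref{gt},
\[
\xi W'=-i\mu n\,\xi^{3/2}e^{i\xi^n}\widehat{V^p},\qquad\text{and so}\qquad(|W|^2)'=2\mu n\,\xi\,\im\big(\widehat{V^p}\,\overline{\widehat V}\big).
\]
Multiplying by $m(\xi/L)$, integrating over $(0,\infty)$ and using Plancherel's theorem, we obtain
\begin{equation}\label{flux}
|A|^2-|c|^2=2\pi\mu n\lim_{L\to\infty}\int V^p\,P_{\le L}V_x\,dx.
\end{equation}
For mBO, $V^pV_x$ need not be integrable, so the limit requires some care. We exchange the frequency cut-off for a spatial one. Set $\rho=(|x|/n)^{1/\alpha}$. Estimate \eqref{exchange} below gives
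\[
|P_{\le L}V_x-m(\rho/L)V_x|\lesssim_V L^{\eta+\frac12-\alpha}+\one_{N\sim L}\,L^{\eta-\frac n4}NR.
\]
As $\beta=\frac12$, we have $U\sim R=\jap{x}^{-1/2}$. Thus $U^p\in L^1$ and, by \eqref{weights}, $U^pNR\lesssim\jap{x}^{-1}$. The exchange therefore modifies the integral in \eqref{flux} by $O(L^{\eta+1/2-\alpha}+L^{\eta-n/4})$, which tends to $0$ because $\eta<\frac12$. Finally,
\[
\int m(\rho/L)V^pV_x\,dx=-\frac1{p+1}\int V^{p+1}\,\partial_x\big(m(\rho/L)\big)\,dx\longrightarrow0,
\]
since $V$ vanishes at infinity and the cut-off has total variation $2$.
\end{proof}

\section{Pointwise and multilinear estimates -- Proof of Proposition \ref{prop:point}}\label{sec:point}

By scaling, it suffices to consider $t=1$. For later use, we allow $1\le t\le2$. Suppose that $\|u\|_{X_t}\le M$, and set
\[
\rho=\Big(\frac{|x|}{nt}\Big)^{1/\alpha},\qquad \phi(x)=x\rho-t\rho^n,\qquad a(x)=\one_{x>0}\,\frac{e^{-i\pi/4}}{\sqrt{2\pi n\alpha t}}\,\rho^{\beta-n/2}g(\rho).
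\]

\begin{lemma}\label{lem:osc}
Let $w$ be supported in $[\frac12,2]$, with $\|w\|_{C^1}\lesssim1$, and let
\[
I_K(x)=\frac1{2\pi}\int_0^\infty e^{i(x\xi-t\xi^n)}\xi^{\beta-1}g(\xi)\,w(\xi/K)\,d\xi.
\]
Then
\begin{align}
|I_K|&\lesssim MK^\beta\jap{Kx}^{-1},&&K\le1,\label{low}\\
|I_K-w(\rho/K)\,ae^{i\phi}|&\lesssim\frac{MK^{\beta+\eta-1}}{|x|+K^\alpha}+\one_{N\sim K}\,MRK^{\eta-n/4},&&K>1.\label{high}
\end{align}
\end{lemma}

\begin{proof}
The substitution $\xi=K\zeta$ gives
\[
I_K=\frac{K^\beta}{2\pi}\int e^{i\tau\psi(\zeta)}F(\zeta)\,d\zeta,\qquad \tau=K^n,\quad \psi=K^{-\alpha}x\zeta-t\zeta^n,\quad F=\zeta^{\beta-1}g(K\zeta)w(\zeta),
\]
where $\|F\|_{H^1}\lesssim M\jap{K}^\eta$. If $K\le1$, we include $e^{-i\tau t\zeta^n}$ in the amplitude. A direct bound and one integration by parts then give \eqref{low}.

Let $K>1$ and $\zeta_0=\rho/K$. If $x\le0$ or $\zeta_0\notin[\frac14,4]$, then $w(\zeta_0)a=0$. Also, $|\psi'|\gtrsim1+K^{-\alpha}|x|$ and $|\psi''|\lesssim1$ on the support of $F$. One integration by parts gives the first term in \eqref{high}.

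Otherwise, $N\sim K$ and $\zeta_0$ is a nondegenerate critical point of $\psi$. On $[\frac18,8]$, write $F(\zeta)=F(\zeta_0)+\int_{\zeta_0}^\zeta F'$. By stationary phase, the constant $F(\zeta_0)$ contributes $w(\zeta_0)ae^{i\phi}+O(MK^\beta\tau^{-1})$ to $I_K$. For $s>\zeta_0$, van der Corput's lemma gives
\[
\Big|\int_s^8e^{i\tau\psi}d\zeta\Big|\lesssim\min\big\{\tau^{-1/2},(\tau|s-\zeta_0|)^{-1}\big\},
\]
and the same bound holds for $\int_{1/8}^s$ when $s<\zeta_0$. The right-hand side has norm $O(\tau^{-3/4})$ in $L^2(ds)$. By Fubini's theorem and Cauchy--Schwarz, the remaining contribution to $I_K$ is $O(MK^{\beta+\eta-3n/4})$. This is the second term in \eqref{high}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
\textit{Step 1. Pointwise bounds.} For $j=0,1$, we have $\partial_x^jP_Ku=2K^j\re I_K$ with a suitable $w$. Lemma \ref{lem:osc} immediately gives the first bound in \eqref{multi}. Summing \eqref{low},
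\begin{equation}\label{b}
\sum_{K\le1}|P_Ku|\lesssim M\jap{x}^{-\min\{\beta,1/2\}}\lesssim MU,\qquad \sum_{K\le1}|\partial_xP_Ku|\lesssim M\jap{x}^{-1}\le MNR.
\end{equation}
For $0<s<\alpha$, we have
\[
\sum_{K>1}\frac{K^s}{|x|+K^\alpha}\lesssim_s N^{s-\alpha}\le N^{s-\beta}R,
\]
because $\alpha\ge n/2$. We use this with $s=\beta-\delta\ge\beta+\eta-1$, and with $s=\beta+\eta<\alpha$. Since $\eta<n/4$, estimates \eqref{high} and \eqref{b} yield
\begin{equation}\label{sum}
\sum_K|P_Ku|\lesssim MU,\qquad\sum_K|\partial_xP_Ku|\lesssim MNR.
\end{equation}
Both series converge locally uniformly. This proves that $u\in C^1$ and that \eqref{disp} holds.

\textit{Step 2. The nonlinear term.} We must show that $\|P_K(u^p)\|_{L^2}\lesssim M^pK^{\beta-3/2}$. For $K\le16p$, this follows from $U^p\in L^2$. For $K>16p$, let $J_0$ be the largest dyadic number not exceeding $K/(8p)$. Then $P_K((P_{\le J_0}u)^p)=0$, and so \eqref{sum} and \eqref{weights} give
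\[
\|P_K(u^p)\|_{L^2}\lesssim\|u^p-(P_{\le J_0}u)^p\|_{L^2}\lesssim M^{p-1}\sum_{J>J_0}\|N^{-1}P_Ju\|_{L^2}.
\]
For $J>1$, we have $N(|x|+J^\alpha)\ge J\jap{x}$. Therefore \eqref{high} implies
\[
\|N^{-1}P_Ju\|_{L^2}\lesssim M\|N^{-1}R\|_{L^2(N\sim J)}+MJ^{\beta+\eta-2}\lesssim MJ^{\beta-3/2}.
\]
Summing in $J$ completes the proof.
\end{proof}

We record two further consequences of Lemma \ref{lem:osc}. First, with $b=P_{\le1}u$, the summation in Step 1 shows that
\begin{equation}\label{wave}
u-b=2\re(ae^{i\phi})+O(MRN^{-\delta})\qquad\text{if }\rho\ge2.
\end{equation}
Second, for $L\ge2$,
\begin{equation}\label{exchange}
|P_{\le L}u_x-m(\rho/L)u_x|\lesssim ML^{\beta+\eta-\alpha}+\one_{N\sim L}\,ML^{\eta-n/4}NR.
\end{equation}
Indeed, for fixed $x$, the left-hand side is the modulus at $x$ of the function obtained by applying the multiplier $m(|\xi|/L)-m(\rho/L)$ to $u_x$. This multiplier vanishes at $\xi=\rho$, so the main term in \eqref{high} is absent from each dyadic piece. Only the pieces with $K\gtrsim L$ occur if $N\ll L$, and only those with $K\lesssim L$ occur if $N\gg L$. Summing \eqref{low} and \eqref{high}, multiplied by $K$, gives \eqref{exchange}.

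\section{Estimates for the linearized equation -- Proof of Proposition \ref{prop:lin}}\label{sec:lin}

Set $r=\beta-\frac12+\eta+\nu$. By the choice of $\eta$, we may fix $\nu_0$ so small that, for $|\nu|\le\nu_0$, the number $r$ stays in a compact subset of $(0,1)$ and $\nu+r\beta$ stays bounded below by a positive constant. If $\beta>\frac12$, we also take $\nu_0<\beta-\frac12$. Write $h_J=P_Jh$.

\begin{lemma}\label{lem:comm}
Suppose that $|q|\le\kappa U^{p-1}$, $|q_x|\le\kappa\jap{x}^{-\sigma}$, and $[h]_J\le J^\nu\jap{J}^\eta$ for all $J>0$, where $q,h\in H^\infty$ are real. Then
\[
\Big|\int P_K\partial_x(qh)\,h_K\,dx\Big|\lesssim\kappa K^r\|h_K\|_{L^2}\qquad\text{for all }K>0.
\]
\end{lemma}

\begin{proof}
The hypothesis says that $\|h_J\|_{L^2}\le J^{\beta-1/2+\nu}$ for $J\le1$, and that $\|h_J\|_{L^2}\le J^r$ for $J>1$. We decompose the factor $h$ inside $\partial_x(qh)$ into its pieces $h_J$.

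\medskip\noindent\textbf{Case 1: $J\le1$ and $\beta>\frac12$.} Here $\|P_{\le1}h\|_{H^1}\lesssim1$, so $\|qP_{\le1}h\|_{H^1}\lesssim\kappa$. Hence
\[
\|P_K\partial_x(qP_{\le1}h)\|_{L^2}\lesssim\kappa\min\{1,K\}\le\kappa K^r.
\]

\medskip\noindent\textbf{Case 2: $J\le1$ and $\beta\le\frac12$.} By \eqref{weights}, $\|q\|_{L^2}\lesssim\kappa$. Bernstein's inequality gives
\[
\|qh_J\|_{L^2}+\|q\,\partial_xh_J\|_{L^2}\lesssim\kappa J^{\beta+\nu}.
\]
Splitting at $|x|=1/J$, and using Bernstein's inequality in the inner region, we also get
\[
\|q_xh_J\|_{L^2}\le\kappa\|\jap{x}^{-\sigma}h_J\|_{L^2}\lesssim\kappa J^\sigma\|h_J\|_{L^2}\le\kappa J^\nu,
\]
since $\sigma=\frac12-\beta<\frac12$. Therefore
\[
\|P_K\partial_x(qh_J)\|_{L^2}\lesssim\kappa J^\nu\min\{1,KJ^\beta\}\le\kappa K^rJ^{\nu+r\beta},
\]
which is summable over $J\le1$.

\medskip\noindent\textbf{Case 3: $J>1$ and $K\le4$.} Multiplication by $q$ has norm $O(\kappa)$ on $H^1$, and hence on $H^{-1}$. Thus
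\[
\sum_{J>1}\|P_K\partial_x(qh_J)\|_{L^2}\lesssim\kappa K\sum_{J>1}J^{r-1}\lesssim\kappa K^r.
\]

\medskip\noindent\textbf{Case 4: $J>8K$ and $K>4$.} By the Fourier supports, we may replace $q$ with $q-P_{\le J/8}q$, which is $O(\kappa/J)$ in $L^\infty$. These terms have total $L^2$ norm $\lesssim\kappa K\sum_{J>8K}J^{r-1}\lesssim\kappa K^r$.

\medskip\noindent\textbf{Case 5: $1<J\le8K$ and $K>4$.} Let $f=\sum_{1<J\le8K}h_J$. Then $\|f\|_{L^2}\lesssim K^r$ and $P_Kf=h_K$, so
\[
P_K\partial_x(qf)=\partial_x(qh_K)+\partial_x[P_K,q]f.
\]
The first term contributes $\frac12\int q_xh_K^2=O(\kappa K^r\|h_K\|_{L^2})$. If $k$ is the convolution kernel of $P_K$, the operator $\partial_x[P_K,q]$ has kernel
\[
k'(x-y)\big(q(y)-q(x)\big)-k(x-y)\,q_x(x).
\]
By Schur's test, its norm on $L^2$ is $O(\|q_x\|_{L^\infty})=O(\kappa)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
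Let
\[
B=\sup_{0\le t\le T}\ \sup_{K>0}\ K^{-\nu}\jap{t^{1/n}K}^{-\eta}[h(t)]_K .
\]
This is finite, because $h(t)-E(t)h(0)$ is the $x$-derivative of a function in $C([0,T];H^\infty)$ and $\nu<\frac32-\beta$.

Fix $t>0$ and $\lambda=t^{1/n}$. The function $h_\lambda(s,x)=\lambda^\beta h(\lambda^ns,\lambda x)$ solves \eqref{lin} with coefficient $\lambda^\alpha q(\lambda^ns,\lambda x)$, which is again $\kappa_0$-admissible. Moreover, $[h_\lambda(1)]_{\lambda K}=[h(t)]_K$. Lemma \ref{lem:comm} therefore applies to $\lambda^\nu B^{-1}h_\lambda(1)$. Since the dispersive term is skew-adjoint, undoing the scaling gives
\[
\frac d{dt}[h(t)]_K\lesssim\frac{\kappa_0B}t\,K^\nu\big(t^{1/n}K\big)^\eta\qquad\text{for a.e. }t.
\]
The right-hand side is integrable at $t=0$. Hence
\[
[h(t)]_K\le K^\nu+C\kappa_0BK^\nu\big(t^{1/n}K\big)^\eta ,
\]
and so $B\le1+C\kappa_0B$. If $\kappa_0$ is small, then $B\le2$.
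\end{proof}

\section{Estimates for the profile -- Proof of Proposition \ref{prop:prof}}\label{sec:prof}

Fix a large $\xi$, let $1\le t\le T$, and set
\[
\ell=\xi^{(\alpha-1)/2},\qquad x_0=nt\xi^\alpha,\qquad y=\frac{x-x_0}\ell,\qquad R_0=\xi^{\beta-n/2}.
\]
We use the notation $a,b,\rho,\phi$ of Section \ref{sec:point} for $u(t)$, and write $a_0=a(x_0)$, $b_0=b(x_0)$. Note that $\rho(x_0)=\xi$ and $x_0/\ell\sim\xi\ell=\xi^{n/2}$.

\medskip\textit{Step 1. The wave packet.} Take $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$, and define
\[
\Gamma(t)=\int g(t,\zeta)\,\ell\chi(\ell(\zeta-\xi))\,d\zeta.
\]
The average is taken over a window of relative width $\xi^{-n/2}$. By Cauchy--Schwarz,
\begin{equation}\label{average}
|\Gamma(t)-g(t,\xi)|\lesssim M'\xi^{\eta-n/4}.
\end{equation}
By \eqref{gt},
\begin{equation}\label{Gamma}
\Gamma'=-i\mu\int u^p\,\Psi\,dx,\qquad \Psi(t,x)=\int e^{i(t\zeta^n-x\zeta)}\zeta^{2-\beta}\,\ell\chi(\ell(\zeta-\xi))\,d\zeta.
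\end{equation}
Substitute $\zeta=\xi+k/\ell$. On $|k|\le1$, the function $t(\zeta^n-\xi^n-n\xi^\alpha k/\ell)$ is bounded together with all its $k$-derivatives, uniformly in $\xi$. Hence
\[
\Psi=\xi^{2-\beta}e^{i(t\xi^n-x\xi)}\Psi_0(y),
\]
where $\Psi_0$ ranges over a bounded subset of the Schwartz class. In particular,
\begin{equation}\label{L1}
\int\jap{y}^3|\Psi|\,dx\lesssim\xi^{2-\beta}\ell=\frac{\xi}{R_0}.
\end{equation}
Since $b$ has spectrum in $[-2,2]$, we have $\int b\,\Psi=\int b^p\,\Psi=0$ for large $\xi$.

\medskip\textit{Step 2. The solution on the packet.} In the region $|x-x_0|>x_0/2$, we have $|y|\gtrsim\xi^{n/2}$. The $L^1$ norm of $\Psi$ there decays faster than any power of $\xi$, so this region is negligible in all the integrals below.

In the region $|x-x_0|\le x_0/2$, we have $N\sim\xi$ and $|\rho/\xi-1|\lesssim|y|\xi^{-n/2}$. Using \eqref{norm} for $a$, \eqref{b} for $b$, and Taylor's formula with $\phi'=\rho$, we find
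\[
|a-a_0|\lesssim MR_0\,\xi^{\eta-n/4}\jap{y},\qquad |b-b_0|\lesssim MR_0\,\xi^{-\beta}|y|,\qquad |\phi-\phi_0|\lesssim\xi^{-n/2}|y|^3,
\]
where $\phi_0=x\xi-t\xi^n+y^2/(2n\alpha t)$. Together with \eqref{wave}, this gives
\begin{equation}\label{local}
|b-b_0|+\big|u-b-2\re(a_0e^{i\phi_0})\big|\lesssim MR_0\,\xi^{-\delta}\jap{y}^3.
\end{equation}
In this region, $u$, $b$, $a_0$ and $b_0$ are all $O(MU(x_0))$, and $U(x_0)^{p-1}\lesssim\xi^{-1}$. Therefore
\begin{equation}\label{power}
u^p-b^p=\big(b_0+a_0e^{i\phi_0}+\overline{a_0}e^{-i\phi_0}\big)^p-b_0^p+O\big(M^pR_0\,\xi^{-1-\delta}\jap{y}^3\big).
\end{equation}

\medskip\textit{Step 3. The resonant term.} The main term in \eqref{power} is a trigonometric polynomial in $\phi_0$. The coefficient of $e^{i\phi_0}$ is $Za_0$, where
\begin{equation}\label{Z}
Z=\sum_{0\le2j\le p-1}\frac{p!}{j!\,(j+1)!\,(p-1-2j)!}\,|a_0|^{2j}\,b_0^{\,p-1-2j}
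\end{equation}
is real and $|Z|\lesssim M^{p-1}\xi^{-1}$. For $k\ne1$, the function $e^{ik\phi_0}\Psi$ is $\xi^{2-\beta}e^{i(k-1)\xi^{n/2}y}$ times a function of $y$ that is bounded in the Schwartz class. Its integral decays faster than any power of $\xi$. By \eqref{L1} and \eqref{power},
\[
\int u^p\,\Psi\,dx=Za_0\int e^{i\phi_0}\Psi\,dx+O(M^p\xi^{-\delta}).
\]
The same reasoning, applied to \eqref{local}, gives
\[
a_0\int e^{i\phi_0}\Psi\,dx+O(M\xi^{1-\delta})=\int u\,\Psi\,dx=\int\zeta\,g(t,\zeta)\,\ell\chi(\ell(\zeta-\xi))\,d\zeta=\xi\Gamma+O(M).
\]
Inserting these two relations in \eqref{Gamma}, we obtain
\[
\Gamma'=-i\mu\,\xi Z\,\Gamma+O(M^p\xi^{-\delta}).
\]
We integrate this equation and use \eqref{average}:
\begin{equation}\label{ode}
g(T,\xi)=e^{-i\mu\int_1^T\xi Z\,dt}g(1,\xi)+O\big((M'+M^p)\xi^{-\delta}\big).
\end{equation}
Since $Z$ is real, \eqref{step1} follows.

\medskip\textit{Step 4. The phase.} To deduce \eqref{step2} from \eqref{ode} with $M'=M$, it remains to show that $\xi Z=\Omega+O(C_M\xi^{-\delta})$.

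Consider first the terms with $j\ge1$ in \eqref{Z}. If $p=3$, there is only one, and its contribution to $\xi Z$ is $3\xi|a_0|^2=\gamma_1t^{-1}|g(t,\xi)|^2$. If $p\ge4$, their contribution is $O(M^{p-1}\xi R_0^2U(x_0)^{p-3})$. This is $O(M^{p-1}\xi^{-(p-3)n/2})$ when $\beta\ge\frac12$. By \eqref{weights}, it is $O(M^{p-1}\xi^{-2\alpha\sigma})$ when $\beta<\frac12$.

The term $j=0$ contributes $p\,\xi b_0^{p-1}$. If $\alpha>1$, this is $O(M^{p-1}\xi^{1-\alpha})$ by \eqref{b}.

Suppose finally that $\alpha=1$, so that $\beta=1/(p-1)\le\frac12$ and $x_0=2t\xi$. The proof of \eqref{low} shows that $|P_Ku_0|\lesssim MK^\beta\jap{Kx}^{-1}$ for every $K>0$. Thus $u_0$ is a function, with $|u_0|\lesssim M|x|^{-\beta}$ and $|u_0-P_{\le1}u_0|\lesssim M/|x|$. For $K\le1$, \eqref{duhamel}, \eqref{q} and Bernstein's inequality give
\[
\|P_K(u(t)-u_0)\|_{L^\infty}\lesssim MK^{\beta+2}+M^pK^{3/2}\le C_MK^{\beta+1}.
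\]
Combining this with \eqref{low},
\[
|b_0-u_0(x_0)|\le C_M\Big(x_0^{-1}+\sum_{K\le1}K^\beta\min\{K,\jap{Kx_0}^{-1}\}\Big)\le C_M\,x_0^{-(\beta+1)/2}\le C_M\,x_0^{-\beta-1/4}.
\]
Consequently, $p\,\xi b_0^{p-1}=2\gamma_2\,\xi\,u_0(2t\xi)^{p-1}+O(C_M\xi^{-1/4})$, which finishes the proof. \qed

\end{document}
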